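\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Ot}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ham}{ham}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\title{Sparsest Cut Within $O(\sqrt{\log n})$\\ in Polylogarithmic Depth and Nearly-Linear Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that approximates \textsc{Sparsest Cut} to within $O(\sqrt{\log n})$, the ratio of Arora, Rao and Vazirani, using $m\polylog n$ work and $\polylog n$ depth. The same bounds hold for pseudo-approximating \textsc{Balanced Separator}. Earlier parallel algorithms needed a factor $n^{\Omega(1)}$ more work to reach this ratio, and gave $O(\log^3 n)$ with nearly-linear work.

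The algorithm follows random particles along signed sums of $O(\log n)$ flows. Different particles see different flows, and each may cross polynomially many edges. Our main step shows that there is always a scale $\ell$ at which about $n/\ell$ particles suffice and each can be traced with about $\ell$ work and polylogarithmic depth.
\end{abstract}

\section{Introduction}

Semidefinite programming gives the best known approximations for many graph partitioning problems. A central example is \textsc{Sparsest Cut}, for which Arora, Rao and Vazirani~\cite{ARV} obtained the ratio $O(\sqrt{\log n})$. Such cuts drive divide-and-conquer algorithms on large graphs, so one would like to find them quickly and in parallel.

For packing semidefinite programs (SDPs), Peng, Tangwongsan and Zhang~\cite{PTZ} showed that polylogarithmic depth and nearly-linear work can be had together. They name \textsc{Sparsest Cut} as a motivating problem that their method does not reach. Its relaxation has been described as a covering SDP~\cite{IPS}, and its width is an obstacle to direct parallelization.

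We obtain the guarantee of that relaxation within the same resource bounds. The input is a connected undirected graph $G=(V,E)$ with $n$ vertices and $m$ edges. It has edge capacities $c$ and vertex weights, all positive integers of size $n^{O(1)}$. Let $\mu$ be the weights scaled to a probability distribution. The \emph{sparsity} of a cut $\emptyset\ne S\subsetneq V$ is
\[
\Phi(S)=\frac{c(\partial S)}{\min\{\mu(S),\mu(V\setminus S)\}},
\]
where $\partial S$ is the set of edges leaving $S$. Up to scaling, unit weights give edge expansion and degree weights give conductance. A cut is \emph{$\gamma$-balanced} if both sides have measure at least $\gamma$.

\begin{theorem}[Main Theorem]\label{thm:main}
There is a randomized PRAM algorithm with $m\polylog n$ work and $\polylog n$ depth that, with high probability, outputs a cut $X$ with
$\Phi(X)\le O(\sqrt{\log n})\cdot\min_S\Phi(S)$.
\end{theorem}

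\begin{theorem}\label{thm:bal}
For every constant $\gamma\in(0,1/2]$ there is a constant $\gamma'>0$ and an algorithm with the same work and depth that does the following. If $G$ has a $\gamma$-balanced cut of capacity $B$, then with high probability it outputs a $\gamma'$-balanced cut of capacity $O(\sqrt{\log n})\cdot B$.
\end{theorem}

\subsection{Related Work}

Leighton and Rao~\cite{LR} gave an $O(\log n)$-approximation by linear programming. The ratio $O(\sqrt{\log n})$ of~\cite{ARV} is still the best known in polynomial time. According to a recent preprint~\cite{OAI}, it is tight for that relaxation up to a power of $\log\log n$. Arora, Hazan and Kale~\cite{AHK} achieved it in $\Ot(n^2)$ time.

Faster algorithms use single-commodity flows. With polylogarithmically many flows, the cut-matching game~\cite{KRV} gives $O(\log^2 n)$, which was improved to $O(\log n)$ in~\cite{AK,OSVV}. Sherman~\cite{She09} obtained $O(\sqrt{\log n/\varepsilon})$ with $\Ot(n^{\varepsilon})$ flows. He also showed that the cut-matching game cannot beat $\Omega(\log n/\log\log n)$ without re-routing flow. This bound does not apply here, because we add flows with signs and let them cancel.

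Two parallel results are closest to ours. Kolmogorov~\cite{Kol} arranged Sherman's trade-off into polylogarithmically many rounds of flows, keeping the factor $n^\varepsilon$ in the work; see also~\cite{KS}. Agarwal et al.~\cite{AKL} computed approximate maximum flows with nearly-linear work and polylogarithmic depth, and deduced an $O(\log^3 n)$-approximation for \textsc{Sparsest Cut}. General SDP solvers do not close this gap. The width-independent solvers of~\cite{PTZ,ALO} handle packing constraints, and the iteration bound claimed for mixed programs in~\cite{JLLPT} was withdrawn by its authors.

Several of our tools are borrowed. The outer loop, including its separate treatment of outliers, follows Arora and Kale~\cite{AK}. The shortcutting routine of Lemma~\ref{lem:short} follows the parallel flow decomposition of~\cite{AKL}. Our walk is a discrete relative of lifted Markov chains~\cite{CLP,DHN} and of the zig-zag process~\cite{BFR}. Claim~\ref{cl:star} is a form of the well-linkedness of R\"acke's decompositions~\cite{Rac,RST}. Stars of reduced capacity are also used for maximum flow in~\cite{BBLST}.

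\subsection{Overview}

Matrix multiplicative weights reduces the problem to the following task. Given an embedding of the vertices, find a bounded-degree set of pairs that are far apart in the embedding but rarely straddle the unknown optimal cut. After dimension reduction, ``far apart'' means separated by a constant fraction of $N=O(\log n)$ random hyperplanes.

\medskip\noindent\textbf{Intuitions.}
Route one flow $f_j$ across each hyperplane. Following these flows one after another costs $\sum_j|f_j(e)|$ on an edge $e$. For random signs $u_j$, the sum $\sum_ju_jf_j$ crosses all the hyperplanes at once and costs only $(\sum_jf_j(e)^2)^{1/2}$. This saves a factor $\sqrt N$. We let each particle carry its own sign vector $u$, and update $u$ so that the distribution of the particles never changes.

The difficulty is to find where the particles end up. A particle may cross polynomially many edges, as it does on a long cycle. Pointer jumping would remove the depth. But there are $2^N$ different flows, so it would cost $\Ot(m)$ work for each particle.

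\medskip\noindent\textbf{Work and Depth.}
We therefore divide the graph into pieces of at most $\ell$ vertices. A particle can jump across a piece with $\Ot(\ell)$ work and polylogarithmic depth. We need two things from $\ell$. A particle should enter only $\polylog n$ pieces, which favors large $\ell$. Also $\Ot(n/\ell)$ particles should be able to represent all vertices, which favors small $\ell$.

These two requirements are the two sides of one max-flow min-cut problem. A large flow groups the vertices into $\Ot(n/\ell)$ \emph{clouds} that rarely straddle the optimal cut, and then a few particles per cloud suffice. A small cut certifies that particles enter few pieces. At the first scale where the flow is not large we have both, up to a factor of two in $\ell$.

\section{Background and Notation}

The notation $\Ot(\cdot)$ hides factors of $\polylog n$. ``With high probability'' means with probability $1-n^{-C}$ for any desired constant $C$. Arithmetic operations have unit cost. We write $a_+=\max\{a,0\}$ and $a_-=\max\{-a,0\}$, and $b(S)=\sum_{x\in S}b(x)$ for a function $b$ on vertices.

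\subsection{Flows}

A \emph{flow} $f$ is a list of directed arcs with nonnegative weights. The arcs need not be edges of $G$. Its divergence is $\dv f(x)=\out_f(x)-\inn_f(x)$, and $f(\partial S)$ is the total weight of arcs with exactly one end in $S$. A flow \emph{in $G$} has one arc per edge. We record it as a signed number $f(e)$, so such flows can be added and negated. Its \emph{congestion} is $\max_e|f(e)|/c(e)$.

We use one result as a black box.

\begin{theorem}[Agarwal et al.~\cite{AKL}, building on~\cite{She13,RST}]\label{thm:flow}
Let $G$ be connected, with capacities of polynomially bounded ratio, and let $\delta>0$ be a constant. Each of the following can be computed with high probability in $\Ot(m)$ work and $\polylog n$ depth.
\begin{enumerate}
\item[(a)] Given $b\ne0$ with $b(V)=0$: a flow $f$ in $G$ with $\dv f=b$ and a cut $X$, such that $f$ has congestion at most $(1+\delta)|b(X)|/c(\partial X)$. In particular, one can find a feasible $s$--$t$ flow and an $s$--$t$ cut whose capacity is at most $1+\delta$ times the flow value.
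\item[(b)] A rooted tree of height $\polylog n$ with leaf set $V$ that is an $\alpha$-congestion approximator, where $\alpha=\polylog n$. That is, identify each node with its set of leaves. If $b(V)=0$ and $|b(C)|\le c(\partial C)$ for every node $C$, then $|b(S)|\le\alpha\,c(\partial S)$ for every $S\subseteq V$.
\end{enumerate}
\end{theorem}

A \emph{carrier} of $f$ is a flow $f'$ with $\dv f'=\dv f$ and $f'(\partial S)\le f(\partial S)$ for all $S$. The \emph{excess} of a flow is $\psi(f)=\sum_x\min\{\inn_f(x),\out_f(x)\}$. The next lemma is proved in Appendix~\ref{app:short}.

\begin{lemma}[Shortcutting]\label{lem:short}
Fix a constant $C$. Let $f$ have $k\le n^{O(1)}$ arcs and total weight $n^{O(1)}$. With $\Ot(k)$ work and $\polylog n$ depth one can compute a random carrier $f'$, on the same vertices and with at most $k$ arcs, such that $\E\psi(f')\le n^{-C}$.

Decreasing the arc weights of $f'$ then gives a \emph{pairing} $\omega(x,y)\ge0$ with
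\[
\sum_y\omega(x,y)\le(\dv f(x))_+,\quad
\sum_x\omega(x,y)\le(\dv f(y))_-,\quad
\sum_{x,y}\omega(x,y)\ge\sum_x(\dv f(x))_+-\psi(f').
\]
\end{lemma}

A particle \emph{follows} a flow $g$ by the following rule. At $x$ it stops with probability $\mu(x)/(\mu(x)+\out_g(x))$. Otherwise it moves along an outgoing arc, chosen with probability proportional to weight.

\begin{lemma}\label{lem:follow}
Let $\dv g=\nu-\mu$, where $\nu$ is a probability distribution. A particle that starts from $\nu$ and follows $g$ stops at a vertex with law $\mu$. The expected number of times it uses an arc equals the weight of that arc.
\end{lemma}
\begin{proof}
Put $\theta=\mu+\out_g=\nu+\inn_g$ and $P(x,y)=g(x,y)/\theta(x)$. Then $\theta=\nu+\theta P$. The row sums of $P$ are less than $1$, so $\theta=\sum_{i\ge0}\nu P^i$. This is the expected number of visits to each vertex, and both statements follow.
\end{proof}

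\subsection{Matrix Multiplicative Weights}

A \emph{demand graph} $D$ gives nonnegative weights to pairs of vertices. We write $D(\partial S)$ for the weight of the pairs separated by $S$. For a function $h$ on pairs, $D[h]=\sum D(x,y)h(x,y)$. For an embedding $z$ of the vertices, $D[z]=\sum D(x,y)\|z(x)-z(y)\|^2$.

We call $D$ \emph{narrow} if every vertex $x$ has weighted degree at most $4\mu(x)$. Our demand graphs are stored implicitly, in a form that lets us apply their Laplacians in $\Ot(n)$ work and $\polylog n$ depth.

\begin{lemma}[after Arora and Kale~\cite{AK}]\label{lem:mmw}
Let narrow demand graphs $D_1,\dots,D_T$ be revealed in order, with $T=O(\log n)$. Before $D_t$ is revealed, one can compute in $\Ot(n)$ work and $\polylog n$ depth an embedding $z_t:V\to\R^{O(\log n)}$ with $\E_\mu z_t=0$ and $\E_\mu\|z_t\|^2=1$. This computation succeeds with high probability. If the first $t$ computations succeed, then every cut $S$ satisfies
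\begin{equation}\label{eq:regret}
\sum_{i\le t}D_i[z_i]\le\frac{4}{\mu(S)\mu(V\setminus S)}\sum_{i\le t}D_i(\partial S)+32\ln n .
\end{equation}
\end{lemma}
\begin{proof}
Work in the space of mean-zero functions in $L^2(\mu)$. Let $L_i$ be the operator with quadratic form $g\mapsto D_i[g]$. Narrowness gives $0\preceq L_i\preceq8I$. Put $M_t=\frac18\sum_{i<t}L_i$ and $W_t=\exp(-M_t)$. Let $v_t$ be the embedding whose coordinates are the functions $W_t^{1/2}e/\sqrt{\tr W_t}$, as $e$ runs over an orthonormal basis. It has mean $0$ and variance $1$, and $D_t[v_t]=\tr(L_tW_t)/\tr W_t$.

The Golden--Thompson inequality and the bound $e^{-a}\le1-a/2$ on $[0,1]$ give $\tr W_{t+1}\le(1-D_t[v_t]/16)\tr W_t$. Hence
\[
\sum_{i\le t}D_i[v_i]\le2\lambda_{\min}\Big(\sum_{i\le t}L_i\Big)+16\ln n .
\]
We bound $\lambda_{\min}$ by testing against $\mathbf 1_S-\mu(S)$.

To compute $z_t$, truncate the Taylor series of $\exp((TI-M_t)/2)$ after $O(T)$ terms. This approximates every eigenvalue to within $1\%$. Apply the result to $O(\log n)$ standard Gaussian vectors and rescale to variance $1$. By the Johnson--Lindenstrauss lemma, with high probability all squared distances in $v_t$ are preserved within $\pm15\%$ up to a common scale. In this event, which we call success, $D[z_t]\le2D[v_t]$ for every $D$.
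\end{proof}

\subsection{Reduction to a Bounded-Degree Decision Version}\label{sec:red}

By Appendix~\ref{app:norm} we may assume that $G$ has maximum degree $3$, so $m=O(n)$. The algorithm has a \emph{sparse mode} for Theorem~\ref{thm:main} and a \emph{balanced mode} for Theorem~\ref{thm:bal}. It uses the constants
\[
r=\begin{cases}10&\text{(sparse mode)}\\10/\sqrt\gamma&\text{(balanced mode),}\end{cases}
\qquad\beta=\frac1{20r^3},\qquad\varepsilon=\frac\beta{600},\qquad\eta=\frac\beta{3000},\qquad\kappa=\Big(\frac\beta{300}\Big)^2 .
\]
Let $N=\Theta(\varepsilon^{-2}\log n)$, with a large enough constant.

Given a target $\lambda$, a cut is \emph{good} if it is $\eta/2$-balanced and has capacity at most $\lambda$. In sparse mode, cuts of sparsity at most $\lambda$ also count as good. Every good cut has sparsity $O(\lambda)$. The decision problem is to find a good cut when $\lambda$ is large enough.

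\section{Finding Sparse Cuts}

\begin{theorem}\label{thm:decision}
Let $S^*$ be a cut, $\gamma$-balanced if we are in balanced mode. Suppose $\lambda\le n^{O(1)}$ and
\[
\lambda\ge\frac{144\sqrt N}{\eta\kappa}\,\Phi(S^*).
\]
Then \texttt{decisionCut} returns a good cut with probability at least $1/3$. It uses $\Ot(n)$ work and $\polylog n$ depth.
\end{theorem}

The algorithm relies on the following sampler, which we construct in Section~\ref{sec:eval}. For sign functions $\sigma_1,\dots,\sigma_N:V\to\{\pm1\}$, let $\ham(x,y)$ be the fraction of indices $j$ with $\sigma_j(x)\ne\sigma_j(y)$.

\begin{theorem}[Sampler]\label{thm:sample}
There are procedures \texttt{prepare} and \texttt{sample}, each with $\Ot(n)$ work and $\polylog n$ depth, with the following properties. With high probability, \texttt{prepare}$(\lambda)$ returns either a good cut or a data structure for \texttt{sample}.

Given this structure, let $f_1,\dots,f_N$ be flows in $G$ with congestion at most $1/\lambda$ and $|\dv f_j|\le\mu$. Then \texttt{sample}$(f_1,\dots,f_N)$ returns a random narrow demand graph $D$ of total weight at most $1$. For every cut $S$ and all sign functions $\sigma_1,\dots,\sigma_N$,
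\begin{align}
\E\,D(\partial S)&\le\frac{9\sqrt N}{\eta\lambda}\,c(\partial S),\label{eq:safe}\\
\E\,D[\ham]&\ge\frac1{18N}\sum_{j}\sum_{x}\sigma_j(x)\dv f_j(x)-10\eta.\label{eq:far}
\end{align}
\end{theorem}

\medskip\hrule\smallskip
\noindent\textbf{Algorithm 3.1:} \texttt{decisionCut}$(\lambda)$
\smallskip\hrule\smallskip
\noindent Run \texttt{prepare}$(\lambda)$, and return its cut if it finds one. Then for $t=1,\dots,T=\lceil128\kappa^{-1}\ln n\rceil$:
\begin{enumerate}
\item Compute $z=z_t$ by Lemma~\ref{lem:mmw}. Let $A=\{x:\|z(x)\|>r\}$ and $Z=\{x:\|z(x)\|\le2\}$.
\item \emph{Outlier step}, taken if $\E_\mu[\|z\|^2\mathbf 1_A]\ge1/2$.
\begin{itemize}
\item In balanced mode, set $D_t(x,y)=\mu(x)\mu(y)/\mu(Z)$ for $x\in A$ and $y\in Z$.
\item In sparse mode, apply Theorem~\ref{thm:flow}(a) with $\delta=1$ to $b=\mu\mathbf 1_A-\frac{\mu(A)}{\mu(Z)}\mu\mathbf 1_Z$. Return the cut if it is good. Otherwise let $D_t$ be the pairing of the flow.
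\end{itemize}
\item \emph{Spread step}, taken otherwise. For each $j\le N$ in parallel:
\begin{itemize}
\item Draw a standard Gaussian vector $\xi_j$ and let $\sigma_j(x)=\operatorname{sign}\langle\xi_j,(z(x),1)\rangle$. Let $P_j=\{x:\sigma_j(x)=1\}$ and $p_j=\min\{\mu(P_j),1-\mu(P_j)\}$.
\item If $p_j<\beta/4$, set $f_j=0$ and $F_j=0$.
\item Otherwise give the edges of $G$ capacities $c/\lambda$. Join each $x\in P_j$ to a source and every other $x$ to a sink, with capacity $\mu(x)$. Apply Theorem~\ref{thm:flow}(a) with $\delta=1$. Let $F_j$ be the flow value and $f_j$ the restriction of the flow to $G$. If $F_j<p_j/4$, return the cut.
\end{itemize}
Set $D_t=\texttt{sample}(f_1,\dots,f_N)$.
\end{enumerate}
\hrule\medskip

\subsection*{Bounding the Progress in a Round}

A round relies on high-probability events for the embedding, the hyperplanes, the flows and the pairing. All of them are decided before \texttt{sample} is called. In the next lemma, the expectations are over the coins of \texttt{sample} only.

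\begin{lemma}[Progress]\label{lem:progress}
Assume the hypotheses of Theorem~\ref{thm:decision}, and that the high-probability events of round $t$ occur. Then the round returns a good cut, or it produces a narrow $D_t$ with
\[
\E\,D_t[z_t]\ge\kappa
\qquad\text{and}\qquad
\frac{\E\,D_t(\partial S^*)}{\mu(S^*)\mu(V\setminus S^*)}\le\frac18\,\E\,D_t[z_t].
\]
\end{lemma}

We use one fact about the hyperplanes, proved after the lemma.

\begin{claim}\label{cl:signs}
In a spread step, with high probability, $\frac1N\sum_jp_j\ge\beta/2$ and
\[
\ham(x,y)\le\tfrac12\|z(x)-z(y)\|+\varepsilon\qquad\text{for all }x,y.
\]
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:progress}]
We have $\mu(S^*)\mu(V\setminus S^*)\ge\frac12\min\{\mu(S^*),\mu(V\setminus S^*)\}$. So by the choice of $\lambda$, the second inequality follows from the first whenever $D_t$ satisfies~\eqref{eq:safe}.

\emph{Outlier step.} By Markov's inequality, $\mu(A)\le1/r^2$ and $\mu(Z)\ge3/4$. Thus $D_t$ has degrees at most $\mu$. For $x\in A$ and $y\in Z$ we have $\|z(x)-z(y)\|\ge0.8\|z(x)\|$.

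In balanced mode this gives $D_t[z]\ge0.32$. Also $D_t(\partial S^*)\le\mu(A)\le\gamma/100$ and $\mu(S^*)\mu(V\setminus S^*)\ge\gamma/2$. Both inequalities follow.

In sparse mode, $|b|\le\mu$ and $b(V)=0$. So the cut $X$ has $|b(X)|\le\min\{\mu(X),\mu(V\setminus X)\}$, and the flow has congestion at most $2/\Phi(X)$. If $X$ is not good, this is at most $2/\lambda$, and $D_t$ satisfies~\eqref{eq:safe}. With high probability the excess in Lemma~\ref{lem:short} is at most $\frac12\min_x\mu(x)$. Then each $x\in A$ has degree at least $\mu(x)/2$, so $D_t[z]\ge0.16$.

\emph{Spread step.} Suppose $F_j<p_j/4$ and $p_j\ge\beta/4$. The source side $X\subseteq V$ of the cut satisfies
\[
\mu(P_j\,\triangle\,X)+c(\partial X)/\lambda\le2F_j<p_j/2 .
\]
So $X$ is $\beta/8$-balanced and has capacity at most $\lambda$. It is therefore good.

If no cut is returned, then $F_j\ge(p_j-\beta/4)/4$ for every $j$. By Claim~\ref{cl:signs}, the average of the $F_j$ is at least $\beta/16$. The flows meet the hypotheses of Theorem~\ref{thm:sample}, and $\sum_x\sigma_j(x)\dv f_j(x)=2F_j$. So~\eqref{eq:safe} holds, and~\eqref{eq:far} gives $\E D_t[\ham]\ge\beta/144-\beta/300$. Since $D_t$ has total weight at most $1$, Claim~\ref{cl:signs} yields
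\[
\E\sum_{x,y}D_t(x,y)\|z(x)-z(y)\|\ge2\Big(\frac\beta{144}-\frac\beta{300}-\varepsilon\Big)\ge\frac\beta{300}.
\]
The Cauchy--Schwarz inequality gives $\E D_t[z]\ge\kappa$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:signs}]
Let $\vartheta(x,y)$ be the angle between $(z(x),1)$ and $(z(y),1)$. A random hyperplane separates these vectors with probability $\vartheta/\pi$. By Hoeffding's inequality, with high probability $|\ham-\vartheta/\pi|\le\varepsilon$ for all pairs. Both vectors have norm at least $1$, so normalizing them does not increase their distance. Hence $\vartheta\le\frac\pi2\|z(x)-z(y)\|$, which gives the second statement.

The line through the two vectors is at distance at least $1$ from the origin. So the parallelogram they span has area at least $\|z(x)-z(y)\|$. For $x,y\notin A$ this gives
\[
\vartheta\ge\sin\vartheta\ge\frac{\|z(x)-z(y)\|}{1+r^2}\ge\frac{\|z(x)-z(y)\|^2}{2r(1+r^2)} .
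\]
Let $U=V\setminus A$. In a spread step, $\E_\mu[\|z\|^2\mathbf 1_U]>1/2$ and $\|\E_\mu[z\mathbf 1_U]\|=\|\E_\mu[z\mathbf 1_A]\|\le1/(2r)$. For independent $x,y\sim\mu$ we obtain
\[
\E\big[\mathbf 1_U(x)\mathbf 1_U(y)\|z(x)-z(y)\|^2\big]
=2\mu(U)\E_\mu[\|z\|^2\mathbf 1_U]-2\|\E_\mu[z\mathbf 1_U]\|^2\ge\tfrac12 .
\]
Therefore $\E\ham(x,y)\ge\frac1{4\pi r(1+r^2)}-\varepsilon\ge\beta$. Finally, $\E\ham(x,y)=\frac1N\sum_j2p_j(1-p_j)\le\frac2N\sum_jp_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decision}]
There are $O(\log n)$ rounds, each with $\Ot(n)$ work and polylogarithmic depth. Let $t^*\le T$ be the number of rounds completed before a cut is returned or a high-probability event fails. Whether $t\le t^*$ is decided before the coins of \texttt{sample} in round $t$ are tossed.

Put $\Gamma=\E\sum_{t\le t^*}D_t[z_t]$. Take expectations in~\eqref{eq:regret} with $S=S^*$ and apply Lemma~\ref{lem:progress}. This gives $\Gamma\le\Gamma/2+32\ln n$ and $\Gamma\ge\kappa\,\E t^*$. Thus $\E t^*\le T/2$, and $t^*<T$ with probability at least $1/2$. Failures have total probability at most $1/6$.
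\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:bal}]
Let $S^*$ be the optimal cut. Its sparsity lies between $1$ and $n^{O(1)}$. Run \texttt{decisionCut} in parallel for every power of two $\lambda$ in a polynomial range, with $O(\log n)$ independent repetitions each. With high probability, some run with $\lambda=O(\sqrt{\log n})\Phi(S^*)$ returns a good cut. In sparse mode, output the sparsest cut found. In balanced mode, $\Phi(S^*)\le B/\gamma$, and we output the cheapest $\eta/2$-balanced cut found.
\end{proof}

\section{Evaluating the Walk in Parallel}\label{sec:eval}

We now prove Theorem~\ref{thm:sample}. We first define the walk without regard to its cost. We then choose the scale, and finally combine the two.

\subsection{The Walk}

Put $a_j(x)=\dv f_j(x)/\mu(x)\in[-1,1]$. For $u\in\{\pm1\}^N$, let $g_u=\frac1N\sum_ju_jf_j$. For uniformly random $u$, every edge satisfies
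\begin{equation}\label{eq:cancel}
\E|g_u(e)|\le\frac1N\Big(\sum_jf_j(e)^2\Big)^{1/2}\le\frac{c(e)}{\lambda\sqrt N}.
\end{equation}

The state of the walk is a pair $(x,u)$. Initially $x\sim\mu$, and $u$ is uniform and independent of $x$. One \emph{step} has two parts.
\begin{enumerate}
\item Pick $j$ uniformly. Reset $u_j$ to a random sign with mean $a_j(x)$.
\item Starting at $x$, follow a carrier of $g_u$ until the particle stops.
\end{enumerate}
The carrier may be any function of $u$ and a fresh random seed. This freedom is what the parallel implementation will use.

Let $(x_t,u^t)$ be the state after $t$ steps. Independently of the walk, let $\tau=N$ with probability $1/3$, and otherwise let $\tau$ be uniform in $\{0,\dots,N-1\}$.

\begin{lemma}[Walk]\label{lem:walk}
For any choice of carriers, the following hold.
\begin{enumerate}
\item[(a)] Each $(x_t,u^t)$ has the initial law. In each step, the sign vector after the reset is uniform and independent of the seed. Given both, the expected number of uses of an arc of the carrier equals its weight.
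\item[(b)] For every $S$, the expected number of moves across $\partial S$ in $N$ steps is at most $\sqrt N\,c(\partial S)/\lambda$.
\item[(c)] For every $j$ and $\sigma:V\to\{\pm1\}$, we have $\Pr[\sigma(x_\tau)\ne\sigma(x_0)]\ge\frac16\E_\mu[a_j\sigma]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose the state has the initial law. After the reset, $(x,u)$ has probability
\[
2^{-N}\mu(x)\cdot\frac1N\sum_j\big(1+u_ja_j(x)\big)=2^{-N}\big(\mu(x)+\dv g_u(x)\big).
\]
So $u$ is uniform, and given $u$ the vertex has law $\nu=\mu+\dv g_u$. By Lemma~\ref{lem:follow}, for every $u$ and every seed the particle stops with law $\mu$ and uses the arcs as stated.

(b) By (a) and the definition of a carrier, one step contributes at most $\E\,g_u(\partial S)$. Now apply~\eqref{eq:cancel}.

(c) Let $q_t=\Pr[\sigma(x_t)\ne\sigma(x_0)]$ and $\rho_t=\E[u^t_j\,\sigma(x_0)]$. By (a), $\E[u_j^t\,\sigma(x_t)]=0$ and $\E[a_j(x_t)\sigma(x_t)]=\E_\mu[a_j\sigma]$. Replacing $\sigma(x_t)$ by $\sigma(x_0)$ changes either expectation by at most $2q_t$. Hence $\rho_t\le2q_t$, and the reset rule gives
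\[
\rho_{t+1}-\rho_t=\frac{\E[a_j(x_t)\sigma(x_0)]-\rho_t}{N}\ge\frac{\E_\mu[a_j\sigma]-4q_t}{N}.
\]
Sum over $t<N$, using $\rho_0=0$ and $\rho_N\le2q_N$. We get
\[
\E_\mu[a_j\sigma]\le2q_N+\frac4N\sum_{t<N}q_t=6\,\E q_\tau.\qedhere
\]
\end{proof}

\subsection{Choosing the Scale}

Fix the tree of Theorem~\ref{thm:flow}(b). The \emph{pieces} at scale $\ell\ge1$ are the topmost nodes with at most $\ell$ leaves. They partition $V$. Let $d_\ell(x)$ be the total capacity of the edges at $x$ that leave the piece of $x$. Put $K=\sqrt N/\eta$.

A \emph{cloud system} of size $k$ consists of at most $k$ labels $H$ and weights $\omega(x,H)\ge0$, of which $O(n)$ are nonzero. It must satisfy three conditions.
\begin{enumerate}
\item[(C1)] $\sum_H\omega(x,H)\le\mu(x)$ for all $x$, and the total weight is at least $1-3\eta$.
\item[(C2)] Every label has mass $\omega(V,H)\ge\eta/k$.
\item[(C3)] For every $S\subseteq V$, the labels can be placed on the two sides of the cut so that the separated pairs $(x,H)$ have total weight at most $2Kc(\partial S)/\lambda$.
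\end{enumerate}

\begin{lemma}[Scale]\label{lem:scale}
With high probability, in $\Ot(n)$ work and $\polylog n$ depth, one can find either a good cut or a scale $\ell\le2n$ together with both of the following:
\begin{enumerate}
\item[(i)] a cloud system of size $k=\Ot(n/\ell)$;
\item[(ii)] a set $X\subseteq V$ with $\mu(X)\ge1-\eta$, $\;c(\partial X)\le\lambda/K$, and $\;d_\ell(X)\le\alpha\lambda/K$.
\end{enumerate}
\end{lemma}

This lemma is the procedure \texttt{prepare}. For $\ell<n$, call the parents of the pieces \emph{hubs}. Hubs of equal depth in the tree are disjoint and have more than $\ell$ leaves each. So there are $\Ot(n/\ell)$ hubs. For a hub $H$, let $d_H$ be the restriction of $d_\ell$ to the pieces that are children of $H$. We need the following claim, proved after the lemma.

\begin{claim}\label{cl:star}
For every $S\subseteq V$, we have $\sum_H\min\{d_H(S),d_H(V\setminus S)\}\le\alpha\,c(\partial S)$.
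\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
For each power of two $\ell<n$, in parallel, build a graph $G_\ell$ on the vertices and the hubs. The edges of $G$ get capacities $Kc/\lambda$. Each $x$ with $d_\ell(x)>0$ is joined to the parent of its piece, with capacity $Kd_\ell(x)/(\alpha\lambda)$.

Join a source to every $x\in V$ with capacity $\mu(x)$, and treat all the hubs together as the sink. Apply Theorem~\ref{thm:flow}(a) with $\delta=\eta/2$. Call the scale \emph{covered} if the flow value is at least $1-\eta$. The first power of two that is at least $n$ is declared uncovered. Let $\ell$ be the smallest uncovered scale.

\emph{The set $X$.} If $\ell\ge n$, there is only one piece, and $X=V$ satisfies (ii). Otherwise the source side $X\subseteq V$ of the cut at scale $\ell$ satisfies
\[
\mu(V\setminus X)+\frac K\lambda c(\partial X)+\frac K{\alpha\lambda}d_\ell(X)\le(1+\eta/2)(1-\eta)\le1-\frac\eta2 .
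\]
This gives $\mu(X)\ge\eta/2$ and the last two bounds in (ii). If $\mu(X)<1-\eta$, then $X$ is a good cut and we return it. Otherwise (ii) holds.

\emph{The clouds.} If $\ell=1$, give each vertex its own label with weight $\mu(x)$, and let $k=n$. If $\ell>1$, the scale $\ell/2$ is covered. Restrict its flow to $G_{\ell/2}$. The divergence $b$ of this flow satisfies $|b|\le\mu$ on $V$ and $b(V)\ge1-\eta$. Compute its pairing by Lemma~\ref{lem:short}. With high probability the excess is at most $\eta$.

The pairs that start in $V$ then have weight at least $\sum_{x\in V}b(x)_+-\eta$. Of this, at most $\sum_{x\in V}b(x)_-$ ends in $V$. So the pairs from $V$ to hubs have weight at least $1-2\eta$. Keep only these pairs. Use the hubs as labels, and let $k$ be their number.

In both cases, delete the labels of mass less than $\eta/k$. This loses weight at most $\eta$, so (C1) and (C2) hold.

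Condition (C3) is trivial for $\ell=1$. For $\ell>1$, place each hub $H$ on the side of $S$ that has more $d_H$-weight. By Claim~\ref{cl:star} at scale $\ell/2$, the resulting cut of $G_{\ell/2}$ has capacity at most $2Kc(\partial S)/\lambda$. The pairing is dominated by a carrier of a feasible flow, so it sends no more than this across the cut.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:star}]
For each hub $H$ choose $b_H:V\to\R$ with $|b_H|\le d_H$, $b_H(V)=0$, and
\[
b_H(S)=\min\{d_H(S),d_H(V\setminus S)\}.
\]
A positive multiple of $d_H$ on $S$ and a negative multiple of $d_H$ off $S$ will do, or zero if the minimum is zero. Let $b=\sum_Hb_H$, and consider a tree node $C$.

If $C$ contains $H$ or is disjoint from it, then $b_H(C)=0$. If $C$ lies below a child of $H$ that is not a piece, or equals such a child, then $b_H$ vanishes on $C$. So $b_H(C)\ne0$ only if $C$ lies within a piece whose parent is $H$. This can hold for only one $H$. In that case every edge counted by $d_\ell(C)$ leaves the piece, and therefore leaves $C$. Hence $|b(C)|\le c(\partial C)$ for every node $C$. Theorem~\ref{thm:flow}(b) gives $b(S)\le\alpha\,c(\partial S)$.
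\end{proof}

\subsection{The Sampler}

Fix the output of Lemma~\ref{lem:scale}. We use the following carrier for $g_u$. Keep the arcs between different pieces. Inside each piece, replace the restriction of $g_u$ by the output of Lemma~\ref{lem:short}, with $C=1$. The coins of that lemma come from the seed of the current step, a string of $\Ot(\ell)$ bits that is reused for every piece. For fixed $u$ and seed, this defines a single carrier on all of $V$.

We never compute the whole carrier. At each vertex it visits, the particle evaluates $g_u$ on the $O(\ell)$ edges touching the current piece and shortcuts that piece. It then knows all its outgoing arcs. A visit thus takes $\Ot(\ell)$ work and $\polylog n$ depth.

\begin{claim}\label{cl:moves}
Let $L=\lceil(2N+\alpha)/\eta\rceil$. With probability at least $1-3\eta$, the walk makes at most $L$ moves in its first $N$ steps.
\end{claim}
\begin{proof}
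The walk starts outside $X$ with probability at most $\eta$. By Lemma~\ref{lem:walk}(b), it crosses $\partial X$ with probability at most $\sqrt N/K=\eta$. It remains to bound the number of moves that start in $X$.

Fix $u$ and a seed. Let $i(x)$ and $o(x)$ be the weights of the arcs between pieces that enter and leave $x$. The flow inside the piece of $x$ has divergence $\dv g_u(x)+i(x)-o(x)\le\mu(x)+i(x)$ at $x$. The outflow of its shortcut version is the positive part of this divergence, plus the contribution $\psi(x)$ of $x$ to the excess. So the total outflow of the carrier at $x$ is at most
\[
\mu(x)+i(x)+o(x)+\psi(x).
\]
Sum over $x\in X$ and take expectations. The first terms contribute at most $1$. So do the last terms, as there are at most $n$ pieces. By~\eqref{eq:cancel}, the middle terms contribute at most $d_\ell(X)/(\lambda\sqrt N)$.

By Lemma~\ref{lem:walk}(a), the expected number of moves from $X$ in $N$ steps is therefore at most
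\[
2N+\frac{\sqrt N\,d_\ell(X)}\lambda\le2N+\alpha .
\]
By Markov's inequality, this number exceeds $L$ with probability at most $\eta$.
\end{proof}

Add a \emph{junk} label to the cloud system, and give it the weight $\mu(x)-\sum_H\omega(x,H)$ at each $x$. To \emph{label} a vertex $x$ is to choose $H$ with probability $\omega(x,H)/\mu(x)$. Let $\mu_H$ be the distribution on $V$ proportional to $\omega(\cdot,H)$.

\medskip\hrule\smallskip
\noindent\textbf{Algorithm 4.1:} \texttt{sample}$(f_1,\dots,f_N)$
\smallskip\hrule
\begin{enumerate}
\item Run $R=\Theta(k\eta^{-1}\log n)$ independent trials in parallel. A trial runs the walk for $\tau$ steps, and is rejected if it needs more than $L$ moves. It then labels $x_0$ and $x_\tau$ independently, obtaining $H$ and $H'$. It is also rejected if either label is junk.
\item If some label $H$ occurs more than $4R\,\omega(V,H)$ times among the accepted trials, return $D=0$.
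\item Otherwise return $D=\frac1R\sum\mu_H\otimes\mu_{H'}$, summed over the accepted trials.
\end{enumerate}
\hrule\medskip

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
\emph{Cost.} A trial makes at most $N+L+1=\polylog n$ visits. It therefore takes $\Ot(\ell)$ work and $\polylog n$ depth. There are $R=\Ot(n/\ell)$ trials, so the total work is $\Ot(n)$. We store $D$ as the weights $\omega$ and the list of label pairs. To apply its Laplacian to a function, compute the mean of the function under each $\mu_H$, accumulate these means along the list, and distribute the results back through $\omega$. This takes $\Ot(n)$ work and polylogarithmic depth.

\emph{Narrowness.} The total weight of $D$ is at most $1$. By line 2, the degree of $x$ is at most $\sum_H4\,\omega(V,H)\mu_H(x)\le4\mu(x)$.

For the remaining properties, consider an \emph{ideal trial}, which is never rejected and treats junk like any other label. Write $x=x_0$ and $y=x_\tau$. Given the labels, draw $x'\sim\mu_H$ and $y'\sim\mu_{H'}$ independently. Both $x$ and $y$ have law $\mu$. So each of the pairs $(x',H)$, $(x,H)$, $(y,H')$ and $(y',H')$ has law $\omega$.

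By (C1) and Claim~\ref{cl:moves}, a real trial is rejected with probability at most $3\eta+3\eta+3\eta$. By (C2) and Chernoff bounds, line 2 returns zero with probability at most $\eta$.

\emph{Proof of~\eqref{eq:safe}.} Place the non-junk labels as in (C3). If an accepted trial has $x'$ and $y'$ on opposite sides of $S$, then some link of the chain
\[
x',\;H,\;x,\;y,\;H',\;y'
\]
crosses the cut. Condition (C3) bounds the four links that involve a label, and Lemma~\ref{lem:walk}(b) bounds the middle link. Hence
\[
\E\,D(\partial S)\le\frac{8K+\sqrt N}\lambda\,c(\partial S)\le\frac{9\sqrt N}{\eta\lambda}\,c(\partial S).
\]

\emph{Proof of~\eqref{eq:far}.} Let $w=(\sigma_1,\dots,\sigma_N)/(2\sqrt N)$, so that $\ham(x,y)=\|w(x)-w(y)\|^2$. Let $m_H$ be the mean of $w$ under $\mu_H$. Put
\[
\Delta=\E\|w(x)-m_H\|^2=\E\|w(y)-m_{H'}\|^2 .
\]
The points $x'$ and $y'$ are independent given the labels, so
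\[
\E\ham(x',y')=2\Delta+\E\|m_H-m_{H'}\|^2\ge\tfrac13\,\E\ham(x,y).
\]
The last step applies $\|p+q+s\|^2\le3(\|p\|^2+\|q\|^2+\|s\|^2)$ along the path $w(x),m_H,m_{H'},w(y)$. By Lemma~\ref{lem:walk}(c),
\[
\E\ham(x,y)\ge\frac1{6N}\sum_j\E_\mu[a_j\sigma_j]=\frac1{6N}\sum_j\sum_x\sigma_j(x)\dv f_j(x).
\]
Since $\ham\le1$, rejections and line 2 together reduce the expectation by at most $10\eta$.
\end{proof}

\section{Conclusion}

We have shown that the $O(\sqrt{\log n})$ guarantee for \textsc{Sparsest Cut} and \textsc{Balanced Separator} is attainable with nearly-linear work and polylogarithmic depth. The key fact is Lemma~\ref{lem:scale}: at a suitable scale, the number of particles needed and the cost of tracing one multiply to $\Ot(n)$.

The result has limits. We match the worst-case guarantee of the semidefinite relaxation, but do not compute its value to within $1+\varepsilon$. The sampled demands cross each fixed cut rarely in expectation, but need not be routable. The algorithm is therefore Monte Carlo and gives no certificate of expansion. We have not tried to reduce the logarithmic factors, several of which come from Theorem~\ref{thm:flow}. It would be interesting to produce a certificate within the same work and depth, and to treat general demands or vertex capacities.

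\appendix
\section{Normalized Instances}\label{app:norm}

Replace each vertex $x$ of degree $d$ by a path on $d$ copies, each of weight $\mu(x)/d$. Attach one original edge to each copy, and give the path edges capacity $M$. The new graph has $2m$ vertices and maximum degree $3$, and $\log(2m)=O(\log n)$.

Every cut of $G$ lifts to a cut with the same capacity and balance. Conversely, every cut of capacity less than $M$ is such a lift. Apply Theorem~\ref{thm:decision} to the lift of an optimal cut $S^*$. The good cut it finds has capacity
\[
O(\sqrt{\log n})\,\Phi(S^*)\le O(\sqrt{\log n})\,\frac{c(E)}{\min_x\mu(x)} .
\]
This is less than $M$ when $M$ is a large enough polynomial in $n$. So we may discard all returned cuts that are not lifts.

\section{Shortcutting Flows}\label{app:short}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Delete all loops, and repeat the following round. Every arc picks one of its two ends by a fair coin. At a vertex $x$, lay the incoming arcs that picked $x$ along $[0,\infty)$ as consecutive intervals, with lengths equal to their weights. Do the same for the outgoing arcs that picked $x$. Wherever an interval of $(y,x)$ overlaps an interval of $(x,y')$, replace the overlap by an arc $(y,y')$ of that weight. Keep the parts that overlap nothing, and delete any loops.

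Every resulting arc ends at the right endpoint of an old interval, and different resulting arcs at $x$ end at different points. So the number of arcs does not grow. The divergence is unchanged, and by the triangle inequality no cut gains weight. A round needs only sorting and prefix sums.

Let $b=\dv f$. The total weight of the flow equals $\sum_xb(x)_++\psi$, so $\psi$ falls by at least the total length of the overlaps. At $x$, fix any fractional matching of weight $\min\{\inn(x),\out(x)\}$ between all incoming and all outgoing arcs. Both arcs of a matched pair pick $x$ with probability $1/4$. The overlap at $x$ is at least the matched weight of the pairs that do so. Thus a round multiplies $\E\psi$ by at most $3/4$, and $O(\log n)$ rounds suffice.

For the pairing, set
\[
\omega(x,y)=f'(x,y)\cdot\frac{b(x)_+}{\out_{f'}(x)}\cdot\frac{b(y)_-}{\inn_{f'}(y)}
\]
on the arcs of $f'$. The row and column bounds are immediate. Each of the two factors removes at most $\psi(f')$ from the total weight $\sum_xb(x)_++\psi(f')$, which gives the last bound.
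\end{proof}

\end{document}
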